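# Automorphisms of CAT(0) groups and the iterated JSJ decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iterating the JSJ decomposition of a CAT(0) group $G$ over virtually abelian subgroups $n$ times leaves finitely many conjugacy classes of rigid subgroups. We prove that the outer automorphisms that act trivially on these subgroups, modulo their virtually abelian radicals, form a group of type $F_\infty$. No acylindricity is assumed. It follows that $\mathrm{Out}(G)$ is of type $F_\infty$, and in particular finitely presented, whenever $G$ has a finite hierarchy over virtually abelian subgroups that ends in groups hyperbolic relative to virtually abelian subgroups.

&nbsp;

The automorphisms of a one-ended hyperbolic group can be read from its JSJ decomposition ([RS], [Le]), and there is a similar theory for toral relatively hyperbolic groups [GL2]. Without curvature assumptions this fails even for a single HNN extension of an abelian group. The group $\mathrm{Out}(BS(2,4))$ is not finitely generated [CL], and Andrew, Hughes and Valiunas found further examples among commensurating HNN extensions of $\mathbb Z^n$ [AHV].

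Swarup and Rips asked what survives for CAT(0) groups and for cubulated groups (see [Fi], [Se]). Sela approaches Rips' question through a higher rank JSJ decomposition of hierarchically hyperbolic groups, under a weak acylindricity assumption [Se]. Fioravanti proved that $\mathrm{Out}(G)$ is finitely generated for compact special groups [Fi]. Finiteness properties for free-by-cyclic groups are studied in [AGHW]. It is not known whether $\mathrm{Out}(G)$ is finitely generated for every CAT(0) group.

In this paper we show that virtually abelian splittings, at any depth, never obstruct finite generation. Let $G$ be an arbitrary CAT(0) group. Take its JSJ decomposition over virtually abelian subgroups, then the JSJ decompositions of the rigid vertex groups, and so on. After $n$ steps we obtain a canonical family $\mathcal R_n$ of subgroups. For $R\in\mathcal R_n$ let $\mathrm{Rad}\,R$ be its largest virtually abelian normal subgroup. A finite index subgroup of $\mathrm{Out}(G)$ maps to the finite product $\prod\mathrm{Out}(R/\mathrm{Rad}\,R)$, taken over the conjugacy classes in $\mathcal R_n$. *We prove that the kernel is of type $F_\infty$, for every $G$ and every $n$* (Theorem 4.1).

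If $G$ has a finite hierarchy over virtually abelian subgroups that ends in groups hyperbolic relative to virtually abelian subgroups, this kernel has finite index for large $n$. *Hence $\mathrm{Out}(G)$ and $\mathrm{Aut}(G)$ are of type $F_\infty$* (Theorem 4.2). Already hierarchies of height one include Wise's non-Hopfian group [Wi], the non-biautomatic groups of Leary and Minasyan [LM], and all uniform lattices in the product of $\mathrm{Isom}(\mathbb R^n)$ with the automorphism group of a locally finite tree.

These results do not settle Rips' question. A cubulated group need not split over a virtually abelian subgroup, and we prove nothing about $\mathrm{Out}(R/\mathrm{Rad}\,R)$ when $R$ has no such splitting.

The case $n=1$ rests on the deformation spaces of Forester, Clay, Guirardel and Levitt ([Fo], [Cl], [GL1]), and on the description of automorphisms of graphs of groups in [BJ] and [Le]. The main difficulty lies in the later steps. A rigid vertex group may split further, with the incident edge groups acting hyperbolically. Without acylindricity we cannot conclude that it has only finitely many outer automorphisms preserving those edge groups. The automorphisms at different levels are then coupled by constraints, and these must be shown to define a group with good finiteness properties.

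In section 1 we set up the iterated decomposition. In section 2 we show that the automorphisms of a relatively rigid group virtually fix one of its JSJ trees. The proof combines the Bestvina–Paulin limiting argument with Stallings folds along the axes of the edge groups. In section 3 we record the constraints by patterns in groupoids and prove, by induction down the hierarchy, that they are arithmetic. Our treatment of subgroups that act on lines is close in spirit to the resolutions in [LT]. Section 4 contains the main theorems.

## §1. The iterated JSJ decomposition

Throughout, $G$ acts properly and cocompactly by isometries on a proper CAT(0) space $X$. We call a group *small* if it is finitely generated and virtually abelian. For $V\le G$, a *$V$-tree* is a minimal simplicial $V$-tree without inversions and with small edge stabilizers.

We use the following facts from [BH, Chapter II.7].

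- Virtually solvable subgroups of $G$ are small, and ascending chains of small subgroups stabilize.
- A small subgroup acts cocompactly on a flat in $X$.
- If a finitely generated subgroup $V$ normalizes a free abelian subgroup $A$, then $A$ is a direct factor of a finite index subgroup of $V$.

So a subgroup of $G$ is small if it is small-by-small, or if all its finitely generated subgroups are small. Every subgroup $V$ has a largest small normal subgroup $\mathrm{Rad}\,V$. A small group acting on a tree is elliptic or preserves a unique line, and the stabilizer of a line in a $V$-tree is small.

Type $F_\infty$ is preserved by commensurability, extensions, retracts, and quotients by normal subgroups of type $F_\infty$. We also use Brown's criterion: a group acting cocompactly on a contractible complex with cell stabilizers of type $F_\infty$ is of type $F_\infty$ ([Ge, Chapter 7]).

**Lemma 1.1.** *Let $P,H\le G$ be small. The embeddings $P\to H$ induced by conjugation in $G$ fall into finitely many $H$-conjugacy classes. In particular, $N_G(P)$ has finite image in $\mathrm{Out}(P)$, and $P$ is not conjugate to a proper subgroup of itself.*

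*Proof.* Suppose that a finite generating set $S$ of $P$ moves $x\in X$ by at most $D$. If $gPg^{-1}\le H$, then $gSg^{-1}$ moves the projection of $gx$ to the flat of $H$ by at most $D$. After conjugating in $H$, this projection lies in a fixed compact set. Properness leaves finitely many possibilities.

If $\theta:P\to P$ is induced by conjugation, two distinct powers of $\theta$ differ by an inner automorphism of $P$. Their images are nested and have the same finite index, so $\theta$ is onto. ∎

**Lemma 1.2.** *Let $S\subset V\le G$ be finite. Suppose there are $V$-trees $T_k$ and segments $I_k\subset T_k$ with $|I_k|\to\infty$, such that $S$ moves the points of $I_k$ by $o(|I_k|)$. Then $H=\langle S\rangle$ is small.*

*Proof.* Away from the ends of $I_k$, each element of $S$ acts as a translation along $I_k$ of length $o(|I_k|)$. So any given element of $[H,H]$ fixes the middle third of $I_k$ for large $k$. Finitely generated subgroups of $[H,H]$ therefore fix edges, and are small. Hence $[H,H]$ is small, and so is $H$. ∎

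A subgroup $V\le G$ is *quasiconvex* if the geodesics between points of an orbit $Vx$ stay in a bounded neighborhood of $Vx$. Such a subgroup is undistorted and semihyperbolic, and so are the centralizers in $V$ of finitely generated subgroups ([AB], [BH, III.Γ.4]). Semihyperbolic groups are combable, hence of type $F_\infty$ [Al].

**Lemma 1.3.** *If $V$ is quasiconvex, so is every vertex stabilizer $V_v$ of a $V$-tree $T$.*

*Proof.* A geodesic between two points of $V_vx$ is closely followed by a sequence $g_0x,\dots,g_mx$, where $g_0,g_m\in V_v$ and the elements $g_i^{-1}g_{i+1}$ lie in a fixed finite subset of $V$. Consider a maximal run of indices for which $g_iv$ lies in a single component of $T\setminus\{v\}$. Let $ke_0$ be the edge at $v$ that leads into this component. Here $k\in V_v$, and $e_0$ is one of finitely many representatives of the edges at $v$.

At the two ends of the run, $g_i^{-1}ke_0$ belongs to a fixed finite set of edges. So there $g_ix$ is uniformly close to $kF$, where $F$ is the flat of $V_{e_0}$. By convexity the whole run is uniformly close to $kF$, which is uniformly close to $V_vx$. ∎

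Let $V$ be quasiconvex and not small. A subgroup of $V$ is *universally elliptic* if it is elliptic in every $V$-tree. A *JSJ tree* has universally elliptic edge stabilizers, and dominates every tree with this property. We need two groups of known results.

**(J1)** JSJ trees exist, and all have the same elliptic subgroups. A vertex stabilizer that is not small is of one of two kinds.

- It is *rigid*, meaning universally elliptic. Then it has no nontrivial tree in which the incident edge groups are elliptic.
- It is *QH*. It is then an extension of the fundamental group of a compact hyperbolic 2-orbifold $\Sigma$ by a small, universally elliptic fiber, which is its radical. The image of each incident edge group is finite or lies in a boundary subgroup, and every boundary subgroup contains a conjugate of such an image with finite index. Each essential simple closed geodesic $c\subset\Sigma$ defines a one-edge splitting $T_c$ of $V$.

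See [GL3, Theorems 2.16 and 6.5, Proposition 5.21]. The stability condition required there holds because small-by-small subgroups of $G$ are small. We reserve the term QH for vertices that are not rigid.

**(J2)** Suppose the JSJ trees are nontrivial. By Lemma 1.1 they are irreducible and their deformation space is non-ascending. So all reduced JSJ trees have the same vertex stabilizers and the same set $\mathcal E$ of edge stabilizers [GL1, Corollary 7.3].

Consider the JSJ trees in which every edge survives in some reduced collapse. Their edge stabilizers lie in $\mathcal E$, and they have boundedly many orbits of edges. Ordered by collapse, they are the vertices of a contractible $\mathrm{Out}(V)$-complex, the *spine* [GL1, Theorems 6.1 and 7.6].

**Lemma 1.4.** *Let $v$ be a vertex of a reduced JSJ tree of $V$, and let $E\in\mathcal E$. The embeddings $E\to V_v$ induced by conjugation in $V$ fall into finitely many $V_v$-conjugacy classes.*

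*Proof.* The image fixes $v$ and some edge, so it fixes an edge at $v$. There are finitely many $V_v$-orbits of such edges, and Lemma 1.1 applies to each. ∎

**Definition 1.5.** Let $\mathcal R_0=\{G\}$, or $\mathcal R_0=\emptyset$ if $G$ is small. Let $\mathcal R_{n+1}$ consist of the rigid vertex stabilizers, other than the small ones, in the JSJ trees of the members of $\mathcal R_n$.

For $V\le G$, let $\mathrm{Lin}(V)$ be the kernel of $\mathrm{Out}(V)\to\mathrm{Out}(V/\mathrm{Rad}\,V)$.

For $V\in\mathcal R_m$ and $m\le n$, let $M_n(V)\le\mathrm{Out}(V)$ consist of the classes with the following property. For each $R\in\mathcal R_n$ contained in $V$, some representative preserves $R$ and induces the identity on $R/\mathrm{Rad}\,R$. If $G$ is small, set $M_n(G)=\mathrm{Out}(G)$.

A member of $\mathcal R_n$ that does not split belongs to $\mathcal R_{n+1}$ as well. The family $\mathcal R_n$ is $\mathrm{Aut}(G)$-invariant and consists of finitely many conjugacy classes. Its members are quasiconvex by Lemma 1.3.

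A subgroup that is not small fixes at most one vertex of a tree. By induction on $n$, distinct members of $\mathcal R_n$ have small intersection, and each member is its own normalizer in $G$. This has three consequences.

1. If $V\in\mathcal R_n$, then $M_n(V)=\mathrm{Lin}(V)$.
2. Let $V\in\mathcal R_m$ with $m<n$. A class that fixes a JSJ tree of $V$ and acts trivially on the quotient graph lies in $M_n(V)$ if and only if its restriction to each rigid vertex group $V_v\in\mathcal R_{m+1}$ lies in $M_n(V_v)$.
3. The finite index subgroup of $\mathrm{Out}(G)$ that fixes each conjugacy class in $\mathcal R_n$ maps to $\prod\mathrm{Out}(R/\mathrm{Rad}\,R)$, with kernel $M_n(G)$.

## §2. Groups that are rigid relative to small subgroups

In this section $V\le G$ is quasiconvex and not small, and $\mathcal H$ is a finite family of small subgroups of $V$. We assume that $V$ is *rigid relative to $\mathcal H$*: there is no nontrivial $V$-tree in which all members of $\mathcal H$ are elliptic. Let $O\le\mathrm{Out}(V)$ be the group that preserves the conjugacy class of each member of $\mathcal H$.

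Call a $V$-tree $T$ *adapted* if, for each $P\in\mathcal H$, the automorphisms of $V$ that preserve $P$ also preserve its set of $T$-elliptic elements. In that case they preserve the translation lengths of the elements of $P$. Indeed, if $P$ is not elliptic, the kernel of its action on its line is its largest normal subgroup consisting of elliptic elements. The quotient is $\mathbb Z$ or $D_\infty$, whose automorphisms preserve translation length. JSJ trees are adapted.

**Lemma 2.1.** *Let $T$ be adapted, and let $S$ be a finite generating set of $V$. Then*
$$\sup_{\varphi\in O}\ \min_{x\in\varphi T}\ \max_{s\in S}\ d(x,sx)<\infty .$$

*Proof.* Otherwise, rescaling a sequence $\varphi_kT$ and taking an ultralimit gives a nontrivial action of $V$ on an $\mathbb R$-tree. Pass to its minimal subtree $Y$. Each element of each $P\in\mathcal H$ has constant translation length in the trees $\varphi_kT$, so $P$ fixes a point of $Y$.

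Arc stabilizers of $Y$ are small by Lemma 1.2. So they are finitely generated, they satisfy the ascending chain condition, and none is conjugate to a proper subgroup of itself. Under these hypotheses [Gu, Theorem 5.1 and Corollary 5.2] gives two possibilities. Either $Y$ is a line, or $V$ splits relative to $\mathcal H$ over an extension of a cyclic group by an arc stabilizer. In the first case $V$ is small. The second contradicts rigidity. ∎

A bounded orbit need not be finite, since the spine need not be locally finite. We obtain a finite orbit by first unfolding a tree as far as the axes of $\mathcal H$ allow.

**Proposition 2.2.** *Some reduced JSJ tree of $V$ has a finite $O$-orbit.*

*Proof.* We may assume that the JSJ trees are nontrivial. In each $P\in\mathcal H$ that is not elliptic in them, fix a hyperbolic element $p_P$. The *weight* $w(S)$ of a tree $S$ is the sum of the translation lengths of these elements. The weight of a JSJ tree is $O$-invariant. A *morphism* is an equivariant map sending edges to edges. It does not increase weight, and we call it *tight* if it preserves weight.

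Every orbit of edges in a JSJ tree $S$ meets the axis of some $p_P$. Otherwise, collapsing all the other orbits would give a nontrivial tree in which $\mathcal H$ is elliptic. So $S$ has at most $w(S)$ orbits of edges.

For a small subgroup $H$, let $h(H)$ be the largest number of terms in a chain of members of $\mathcal E$ contained in $H$. It is finite, because $\mathcal E$ consists of finitely many conjugacy classes and no member is conjugate to a proper subgroup of itself. The function $h$ is monotone, and $h(H')<h(H)$ whenever $H'\lneq H$ and $H\in\mathcal E$.

Fix a JSJ tree $T_0$, and let $\mathcal U$ be the set of $V$-trees with a tight morphism to $T_0$. These dominate $T_0$ and have universally elliptic edge stabilizers, so they are JSJ trees. Choose $T\in\mathcal U$ with as many orbits of edges as possible. Subject to this, minimize $\sum_{e\in T/V}h(V_e)$. Let $\bar T$ be a reduced JSJ tree obtained by collapsing $T$.

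Any tight morphism $S\to T$ is bijective on orbits of edges, by the first choice. By the second, it does not enlarge the stabilizer of an edge whose image has stabilizer in $\mathcal E$. So it is bijective on the edges lying over those that survive in $\bar T$. Collapsing all other edges, we conclude:

$(*)$ *If there is a tight morphism $S\to T$, then $\bar T$ is a collapse of $S$.*

Let $\varphi\in O$. The vertex stabilizers of $T$ are finitely generated and elliptic in $\varphi T$. By Lemma 2.1 there is an equivariant map $T\to\varphi T$ that sends edges to edge paths of length bounded independently of $\varphi$. After collapsing and subdividing edges of $T$, it becomes a morphism $S_1\to\varphi T$, where $S_1$ ranges over a finite set.

If this morphism is not tight, it identifies two consecutive edges on the axis of some $p_P$. Fold them equivariantly. Modulo $\langle p_P\rangle$ there are finitely many such pairs of edges, and the fold decreases the weight. After boundedly many folds we pass to the minimal subtree. This gives a tight morphism $S'\to\varphi T$, with $S'$ in a finite set that does not depend on $\varphi$. Applying $(*)$ to $\varphi^{-1}S'\to T$ shows that $\varphi\bar T$ is a collapse of $S'$. There are finitely many of these. ∎

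**Lemma 2.3.** *Let $v$ be a QH vertex of a JSJ tree $T$ of $V$. The subgroup of $O$ that fixes $T$ and the orbit of $v$ has finite image in $\mathrm{Out}(V_v/\mathrm{Rad}\,V_v)$.*

*Proof.* This subgroup preserves the boundary subgroups of $\Sigma$, so it acts by mapping classes. Let $c\subset\Sigma$ be an essential simple closed geodesic. We claim that $T_c$ is adapted.

Suppose that $P\in\mathcal H$ is not elliptic in $T_c$. If $P$ is not elliptic in $T$, let $P_1$ be the kernel of its action on its line in $T$. Otherwise $P$ lies in a conjugate of $V_v$, and we let $P_1$ be its intersection with the fiber. In both cases $P_1$ is normal and universally elliptic, and $P/P_1$ is virtually cyclic. So an element of $P$ is elliptic in $T_c$ exactly when it has finite order in $P/P_1$, that is, exactly when it is universally elliptic. This proves the claim.

By Lemma 2.1, the geodesics $\varphi(c)$ have bounded intersection number with a fixed filling closed geodesic. So there are finitely many of them. Every essential simple closed geodesic is crossed by another one [GL3, §5.1]. Hence finitely many of them fill $\Sigma$, and the stabilizer of a filling family in the mapping class group is finite. ∎

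## §3. Patterns and their automorphisms

To glue automorphisms of vertex groups we must keep track of conjugating elements, so we work with groupoids. A *$V$-groupoid* $\mathcal V$ is a connected groupoid with finitely many objects and with vertex group $V$. It is *small* if $V$ is. Automorphisms are required to fix every object. The map $\mathrm{Aut}(\mathcal V)\to\mathrm{Out}(V)$ is onto. Its kernel consists of the *inner* automorphisms, which send an arrow $a:o\to o'$ to $g_{o'}ag_o^{-1}$, for parameters $g_o$ in the vertex groups.

Let $A\lhd V$ be finitely generated and free abelian. We regard it as a subgroup of every vertex group. Let $D(\mathcal V,A)$ be the group of maps $c$ that assign to each arrow an element of $A$ at its target, with
$$c(ab)=c(a)+a\cdot c(b).$$
This is a finitely generated free abelian group, and it is a ring without unit under composition. Each $c$ defines an endomorphism $1+c:a\mapsto c(a)a$, and $(1+c)(1+c')=1+c+c'+cc'$.

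Let $L(\mathcal V,A)$ be the group of automorphisms that preserve $A$ and induce the identity on $\mathcal V/A$. It is the group of units of the form $1+c$ in $\mathbb Z\oplus D(\mathcal V,A)$. So it is an arithmetic subgroup of the algebraic $\mathbb Q$-group of such units in $\mathbb Q\oplus(D(\mathcal V,A)\otimes\mathbb Q)$.

For a small groupoid $\mathcal P$, take $A$ of finite index. Then $L(\mathcal P,A)$ has finite index in $\mathrm{Aut}(\mathcal P)$, and the algebraic group $\mathbf L(\mathcal P)$ does not depend on $A$. We call a subgroup of a finite product $\prod\mathrm{Aut}(\mathcal P_i)$ *arithmetic* if it is commensurable with an arithmetic subgroup of a $\mathbb Q$-subgroup of $\prod\mathbf L(\mathcal P_i)$. A homomorphism between arithmetic groups is *algebraic* if it agrees with a $\mathbb Q$-morphism on a finite index subgroup. Intersections of arithmetic subgroups are arithmetic, and so are their images and preimages under algebraic homomorphisms [PR, §4.1]. Arithmetic groups are of type $F_\infty$ [BS].

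If $\mathcal P'\subset\mathcal P$ is a connected subgroupoid, then *its stabilizer in $\mathrm{Aut}(\mathcal P)$ is arithmetic, and restriction to $\mathcal P'$ is algebraic.* Indeed, the elements $c$ with $c(\mathcal P')\subset A\cap\mathcal P'$ form a subring, on which restriction is a ring homomorphism.

**Definition 3.1.** A homomorphism $\rho:\mathfrak A\to\prod\mathrm{Aut}(\mathcal P_i)$ is *tame* if its image is arithmetic and its kernel is of type $F_\infty$.

A *pattern* in $\mathcal V$ is a finite family $\Pi=(\mathcal P_i)$ of connected small subgroupoids, which may share objects. For $\mathcal O\le\mathrm{Out}(V)$, let $\mathrm{Aut}(\mathcal V;\Pi,\mathcal O)$ be the group of automorphisms that preserve each $\mathcal P_i$ and have outer class in $\mathcal O$. The pair $(\Pi,\mathcal O)$ is *tame* if the restriction map from this group to $\prod\mathrm{Aut}(\mathcal P_i)$ is tame.

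If $\rho$ is tame, then $\mathfrak A$ is of type $F_\infty$. The following rules are immediate from the facts above.

- **(T1)** Tameness is unchanged if we pass to a finite index subgroup of $\mathfrak A$, or divide $\mathfrak A$ by a small normal subgroup contained in $\ker\rho$.
- **(T2)** If $\rho$ is tame, so is its restriction to the preimage of an arithmetic subgroup.
- **(T3)** Let $\pi$ be algebraic and defined on the image of $\rho$. If $\rho$ is tame, so is $\pi\rho$. The converse holds if $\pi$ is injective.
- **(T4)** Let $B'\to B$ be algebraic and onto. Then $\mathfrak A\to B$ is tame if and only if $\mathfrak A\times_BB'\to B'$ is tame.

Here is a consequence of (T2) and (T3). Suppose that some members of a pattern are replaced by a larger small subgroupoid, which is preserved whenever they are. If the new pattern is tame, so is the old one.

**Lemma 3.2.** *Let $V\le G$ be quasiconvex.*

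1. *$(\Pi,\mathrm{Lin}(V))$ is tame for every pattern $\Pi$.*
2. *Suppose $V$ is a QH vertex group of a JSJ tree, and $\Pi$ consists of the incident edge groups, each at its own object. Then $(\Pi,\mathrm{Out}(V))$ is tame.*

*Proof.* Let $A$ be a characteristic free abelian subgroup of finite index in $\mathrm{Rad}\,V$. Put $Q=V/A$ and $\mathcal Q=\mathcal V/A$. Replacing $\mathcal P_i$ by $A\mathcal P_i$, we may assume that every member contains $A$. Let $\bar{\mathcal P}_i\subset\mathcal Q$ be its image.

Some finite index normal subgroup of $V$ has $A$ as a direct factor. Sum the $V$-conjugates of its projection to $A$. The kernel $Q_0$ of the sum is normal in $V$ and meets $A$ trivially, and $A\times Q_0$ has finite index in $V$. Thus $\mathcal V$ is the fiber product of $\mathcal Q$ and $\mathcal V/Q_0$ over the finite groupoid $\mathcal Q/Q_0$.

Let $\mathfrak Q$ be the group of automorphisms of $\mathcal Q$ that preserve $Q_0$ and each $\bar{\mathcal P}_i$, and are trivial on $\mathcal Q/Q_0$. In case (1) we also require them to be inner. They lift to $\mathcal V$, acting trivially on $\mathcal V/Q_0$.

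Put $L=L(\mathcal V,A)$. Then $L\rtimes\mathfrak Q$ has finite index in the group that we are studying. In case (1) this uses that $\mathrm{Out}(Q)\to\mathrm{Out}(V/\mathrm{Rad}\,V)$ has finite kernel, which holds because $\mathrm{Rad}\,V/A$ is finite. Let $\rho$ be the restriction map.

*The image.* On $L$ the map $\rho$ comes from a homomorphism of $\mathbb Q$-algebras, so $\rho(L)$ is arithmetic.

The group $\mathfrak Q$ induces only finitely many outer automorphisms of the vertex group of $\bar{\mathcal P}_i$. In case (1) this follows from Lemma 1.1. In case (2) that vertex group is virtually cyclic. Let $A_i$ be a normal free abelian subgroup of finite index in the vertex group of $\mathcal P_i$. A finite index subgroup of $\mathfrak Q$ then acts on each $\mathcal P_i$ by inner automorphisms with parameters in $A_i\cap Q_0$.

Such automorphisms have the form $1+c$ with $c(A_i)=0$, and any two such elements $c$ have product zero. So $\rho(\mathfrak Q)$ is virtually a finitely generated abelian group $U$ of rational unipotent elements, and $U$ normalizes $\rho(L)$. The group $\rho(L)\rtimes U$ is arithmetic in the semidirect product of the two Zariski closures. Hence its image $\rho(L)U$ is arithmetic.

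*The kernel.* Let $\mathfrak Q_1\le\mathfrak Q$ be the subgroup fixing every $\bar{\mathcal P}_i$ pointwise. Its lift fixes every $\mathcal P_i$ pointwise, so $\ker\rho=\ker(\rho|_L)\rtimes\mathfrak Q_1$. The first factor is arithmetic.

Let $K_j\le Q$ be the vertex groups of the components of the subgroupoid generated by all the objects and all the $\bar{\mathcal P}_i$. They are finitely generated. The inner automorphisms in $\mathfrak Q_1$ form a finite index subgroup of $\prod_jZ_Q(K_j)/Z(Q)$, and $Z(Q)$ is finite.

If $\tilde K_j\le V$ is the preimage of $K_j$, then $Z_A(\tilde K_j)\times Z_{Q_0}(\tilde K_j)$ has finite index in $Z_V(\tilde K_j)$. So $Z_{Q_0}(\tilde K_j)$ is of type $F_\infty$. It embeds in $Z_Q(K_j)$ with finite index, which proves (1).

In case (2) it remains to consider the image of $\mathfrak Q_1$ in $\mathrm{Out}(Q)$. It has finite index in the group of classes that act trivially on the images of the incident edge groups. Since $Q$ is a finite extension of $\pi_1\Sigma$, (J1) shows that this group is, up to finite index and finite kernel, the mapping class group of $\Sigma$. That group is in turn commensurable, up to finite kernel, with the mapping class group of a compact surface ([Fu], [DG, §3]). So it is of type $F_\infty$. ∎

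Now let $V$ be quasiconvex and not small. Let $T$ be a nontrivial JSJ tree of $V$, subdivided so that $T/V$ has no loops. Each object $o$ of a $V$-groupoid $\mathcal V$ carries a copy $T_o$ of $T$, and arrows act as isomorphisms between the copies.

Let $\alpha\in\mathrm{Aut}(\mathcal V)$ have an outer class that fixes $T$. Since $T$ is irreducible, $\alpha$ acts on the trees $T_o$ by unique isometries $\alpha_o$ satisfying
$$\alpha(a)\,\alpha_o=\alpha_{o'}\,a\qquad\text{for }a:o\to o'.$$
We consider only those $\alpha$ that act trivially on $T/V$.

**Definition 3.3.** A *placement* assigns to each object $o$ a vertex or an edge midpoint $x_o\in T_o$, so that every edge of $T/V$ receives at least one object at its midpoint.

For an edge $e$ of $T/V$, the subgroupoid $\mathcal V_e$ has as objects those placed over the midpoint of $e$. Its arrows are those carrying $x_o$ to $x_{o'}$.

For a vertex $v$ of $T/V$, the subgroupoid $\mathcal V_v$ has as objects those for which $x_o$ is within distance $1/2$ of a vertex $y_o$ over $v$. Its arrows are those carrying $y_o$ to $y_{o'}$.

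These groupoids have vertex groups $V_e$ and $V_v$. By Bass–Serre theory, $\mathcal V$ is obtained by gluing the $\mathcal V_v$ along the $\mathcal V_e$. So an automorphism of $\mathcal V$ that fixes the placement is the same thing as a family of automorphisms of the $\mathcal V_v$ that preserve the $\mathcal V_e$ and agree on them.

**Lemma 3.4.** *Fix a placement, subgroups $\mathcal O_v\le\mathrm{Out}(V_v)$, and a pattern $\Pi$ each of whose members lies in some $\mathcal V_v$. Let $\Pi_v$ consist of the members that lie in $\mathcal V_v$, together with the incident $\mathcal V_e$. Let $\mathfrak A$ be the group of automorphisms that fix the placement, preserve the members of $\Pi$, and restrict to classes in the $\mathcal O_v$. If all pairs $(\Pi_v,\mathcal O_v)$ are tame, then restriction from $\mathfrak A$ to the members of $\Pi$ is tame.*

*Proof.* The product of the restriction maps of the groups $\mathrm{Aut}(\mathcal V_v;\Pi_v,\mathcal O_v)$ is tame. The group $\mathfrak A$ is the preimage of the arithmetic subgroup in which the two coordinates belonging to each $\mathcal V_e$ agree. Apply (T2), and then forget the superfluous coordinates by (T3). ∎

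**Proposition 3.5.** *Let $V\in\mathcal R_m$ and $m\le n$. Let $\Pi$ be a pattern in a $V$-groupoid $\mathcal V$, such that $V$ is rigid relative to the vertex groups of the members of $\Pi$. Then $(\Pi,M_n(V))$ is tame.*

*Proof.* We use downward induction on $m$. The case $m=n$ is Lemma 3.2(1), so let $m<n$.

Suppose first that the JSJ tree of $V$ is a point. Either $V\in\mathcal R_{m+1}$ and induction applies, or $V$ is QH. In the latter case Lemma 2.3 allows us to replace $M_n(V)$ by $\mathrm{Lin}(V)$, and Lemma 3.2(1) applies. From now on the JSJ trees are nontrivial.

*Step 1. A normal form for the pattern.* A *link* is a connected subgroupoid with two objects and trivial vertex group. To preserve a link is to fix an arrow.

If an object lies in several members, replace it by one copy for each of them, and join the copies by the tautological arrows, declared to be links. Make each object that lies in no member into a member with trivial group. Neither operation changes the automorphism group or the restriction map. The pattern now consists of links and of *blocks*, and the blocks partition the objects.

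If a link generates a small subgroupoid together with the block or blocks containing its ends, replace these members by that subgroupoid. This preserves rigidity and decreases the number of links, and it suffices to prove tameness of the new pattern. So we may assume:

$(**)$ *No link generates a small subgroupoid together with the blocks containing its ends.*

By Proposition 2.2 and Lemma 2.3, there is a JSJ tree $T$ for which the following subgroup $\mathfrak A$ has finite index in $\mathrm{Aut}(\mathcal V;\Pi,M_n(V))$. It consists of the elements that fix $T$, act trivially on $T/V$, and restrict to $\mathrm{Lin}(V_v)$ at every QH vertex. Subdivide $T$ so that $T/V$ has no loops. We must show that the restriction map $\rho$ is tame on $\mathfrak A$.

*Step 2. Fixed points.* For an object $o$, let $P_o$ be the vertex group of its block at $o$. Let $C_o\subset T_o$ be the fixed subtree of $P_o$ if $P_o$ is elliptic, and its line otherwise. We call the block *elliptic* or *axial* accordingly. The group $\mathfrak A$ preserves $C_o$.

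We claim that if $a:o\to o'$ is a link, then $\mathfrak A$ fixes a vertex or a midpoint in $C_o$.

The group $\mathfrak A$ also preserves $C'=a^{-1}C_{o'}$. If $C_o\cap C'$ is empty, take the point of $C_o$ nearest to $C'$. If it is nonempty and bounded, take its center.

Suppose it is unbounded. We check that $P_o$ and $P'=a^{-1}P_{o'}a$ generate a small group. If both are elliptic, they fix a common edge. Otherwise one of them has a line $\ell$. Replace any group that reflects its line by the index two subgroup that does not. The resulting groups generate a small group by Lemma 1.2. This group contains an element with axis $\ell$, so it preserves $\ell$. Hence each of $P_o,P'$ is either elliptic and preserves $\ell$, or has $\ell$ as its line. So both lie in the stabilizer of $\ell$, which is small.

By $(**)$, the objects $o$ and $o'$ lie in the same block. Choose an arrow $b:o\to o'$ of that block and put $u=b^{-1}a$. By $(**)$ again, $\langle P_o,u\rangle$ is not small. If $C_o$ were a line, we would have $C_o=C'=u^{-1}C_o$, so that $\langle P_o,u\rangle$ would preserve a line. Therefore $P_o$ is elliptic.

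For $\alpha\in\mathfrak A$ we have $\alpha(u)\in P_ou$. Hence the function $x\mapsto d(x,ux)$ on $C_o$ is $\mathfrak A$-invariant. It attains its minimum on a subtree, which is bounded by Lemma 1.2. The center of this subtree is fixed, and the claim follows.

The arrows of an elliptic block identify the trees $C_o$ of its objects, and the identification commutes with $\mathfrak A$. If such a block meets a link, we place all its objects at the point provided by the claim. In an axial block, we place each object that is an end of a link at the point provided by the claim.

Consider next the elliptic blocks that meet no link, and let $Y$ be the product of their trees $C_o$, one for each block. For such a block and $z\in Z_V(P_o)$, take the inner automorphism whose parameters are $z$, transported along the block, and trivial elsewhere. It lies in $\ker\rho$. By Lemma 1.1, $Z_V(P_o)$ has finitely many orbits of edges in $C_o$. So $\ker\rho$ acts cocompactly on $Y$.

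It therefore suffices to prove that $\rho$ is tame on the stabilizer $\mathfrak A_y$ of the barycenter $y$ of each cell of $Y$. For then $\ker\rho$ is of type $F_\infty$ by Brown's criterion, and $\rho(\mathfrak A_y)$ has finite index in $\rho(\mathfrak A)$. We replace $\mathfrak A$ by $\mathfrak A_y$ and place these blocks at the coordinates of $y$.

*Step 3. Completing the placement.* Consider an axial block with vertex group $P$. For each $P$-orbit of edges of its line, add a new object to the block, placed at the midpoint of such an edge. Let $\mathfrak B$ be the group of automorphisms of the enlarged groupoid that extend elements of $\mathfrak A$, preserve the enlarged blocks, and fix the new points.

An element of $\mathfrak A$ extends to $\mathfrak B$ if it acts trivially on the finite quotient of each line by its group $P$. The extension is unique up to the stabilizers in $P$ of the new points. So $\mathfrak B\to\mathfrak A$ has small kernel and an image of finite index. By (T1) and (T3), it suffices to prove tameness for $\mathfrak B$ and the enlarged pattern.

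The objects that are still unplaced lie in axial blocks and in no link. Delete them. Extending an automorphism over these objects amounts to extending its restriction to their blocks. So by (T4), the deletion does not affect tameness.

All objects are now placed. By rigidity, every orbit of edges of $T$ meets the line of some axial block. So we have a placement in the sense of Definition 3.3, and it is fixed by the group.

*Step 4. Cutting the pattern.* Each elliptic block lies in some $\mathcal V_v$.

For a link $a:o\to o'$, the segment $[x_o,a^{-1}x_{o'}]$ is fixed pointwise. Add a copy of $o$ placed at each vertex and midpoint inside this segment, and replace $a$ by the resulting chain of links. This does not change the group, and each new link lies in some $\mathcal V_v$.

Let $\mathcal P$ be an axial block. Its *pieces* are the components of the groupoids $\mathcal P\cap\mathcal V_v$. They generate $\mathcal P$, by Bass–Serre theory applied to its line. So an automorphism fixing the placement preserves $\mathcal P$ if and only if it preserves the pieces. Restriction from the stabilizer of the pieces in $\mathrm{Aut}(\mathcal P)$ to the pieces is algebraic and injective. By (T3), we may replace $\mathcal P$ by its pieces.

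We are now in the setting of Lemma 3.4. At a small or QH vertex, $\mathcal O_v=\mathrm{Lin}(V_v)$, and Lemma 3.2(1) applies. At the remaining vertices, $V_v\in\mathcal R_{m+1}$ and $\mathcal O_v=M_n(V_v)$. There $\Pi_v$ contains the incident edge groups, relative to which $V_v$ is rigid. So $(\Pi_v,\mathcal O_v)$ is tame by induction, and Lemma 3.4 completes the proof. ∎

## §4. Finiteness properties of automorphism groups

**Theorem 4.1.** *Let $G$ be a CAT(0) group and let $n\ge0$. Then $M_n(G)$ is of type $F_\infty$. Thus a finite index subgroup $\mathrm{Out}^0(G)$ of $\mathrm{Out}(G)$ fits in an exact sequence*
$$1\longrightarrow M_n(G)\longrightarrow\mathrm{Out}^0(G)\longrightarrow\prod_{[R]\in\mathcal R_n/G}\mathrm{Out}(R/\mathrm{Rad}\,R)$$
*whose kernel is of type $F_\infty$.*

*Proof.* Suppose that $n=0$, or $G$ is small, or the JSJ tree of $G$ is a point. Then either $M_n(G)=\mathrm{Lin}(G)$, or $G$ is QH and $M_n(G)=\mathrm{Out}(G)$. Apply Lemma 3.2 to the empty pattern in the groupoid with one object. It shows that the preimage of $M_n(G)$ in $\mathrm{Aut}(G)$ is of type $F_\infty$. So is $\mathrm{Inn}(G)=G/Z(G)$, and the result follows.

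In the remaining case we apply Brown's criterion to the action of $M_n(G)$ on the spine of (J2).

*The action is cocompact.* Compare [GL1, §8]. Fix a reduced JSJ tree $T_0$, and let $T$ be a tree in the spine. Its edge stabilizers lie in $\mathcal E$.

A vertex stabilizer $G_v$ is contained in a vertex stabilizer of a reduced collapse of $T$, and the latter fixes a vertex $w\in T$. If $w=v$, then $G_v$ is a vertex stabilizer of $T_0$. Otherwise $G_v$ fixes $[v,w]$, and so $G_v\in\mathcal E$.

Hence $T/G$ can be written as a graph of groups of bounded size, whose groups come from a fixed finite list of subgroups of $G$, and whose edge maps are induced by conjugation in $G$. By Lemmas 1.1 and 1.4, each edge map has finitely many possibilities up to conjugation in its target. So there are finitely many such graphs of groups, up to isomorphisms that are the identity on vertex groups.

Two trees with the same graph of groups differ by an automorphism of $G$ that agrees with an inner automorphism on each vertex stabilizer. Since $n\ge1$, its class lies in $M_n(G)$. There are thus finitely many orbits of vertices in the spine. A simplex is a chain of collapses of a single tree, so there are finitely many orbits of simplices.

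*The stabilizers are of type $F_\infty$.* The stabilizer of a simplex has finite index in the stabilizer of its largest tree $T$. Subdivide $T$, and take a $G$-groupoid with one object placed at the midpoint of each edge of $T/G$.

We apply Lemma 3.4 to the empty pattern. At small and QH vertices take $\mathcal O_v=\mathrm{Out}(G_v)$. At the others take $\mathcal O_v=M_n(G_v)$. The vertex patterns are tame by Lemma 3.2 and Proposition 3.5. So the resulting group $\mathfrak A$ is of type $F_\infty$.

The group $\mathfrak A$ maps onto the finite index subgroup of the stabilizer of $T$ in $M_n(G)$ that acts trivially on $T/G$. The kernel consists of the inner automorphisms that fix the placement. It is a quotient of $\prod_eG_e$, hence small. So the stabilizer is of type $F_\infty$. ∎

A *finite hierarchy* for $G$ is obtained by writing $G$ as the fundamental group of a finite graph of groups with virtually abelian edge groups, doing the same to the vertex groups, and stopping after finitely many steps. The groups at which we stop are *terminal*. The splittings need not be JSJ decompositions. For results on when such a process must stop, see [LT].

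**Theorem 4.2.** *Let $G$ be a CAT(0) group with a finite hierarchy in which each terminal group $W$ is of one of the following kinds:*

1. *$W$ is virtually abelian, or hyperbolic relative to a finite, possibly empty, family of virtually abelian subgroups.*
2. *$W$ does not split over a virtually abelian subgroup, and $\mathrm{Out}(W/\mathrm{Rad}\,W)$ is finite.*

*Then $\mathrm{Out}(G)$ and $\mathrm{Aut}(G)$ are of type $F_\infty$. In particular they are finitely presented.*

*Proof.* Let $n\ge1$ be at least the height of the hierarchy. A member of $\mathcal R_{m+1}$ is elliptic in every tree of the member of $\mathcal R_m$ that contains it. By induction on $m$, every $R\in\mathcal R_n$ therefore lies in a conjugate $W$ of a terminal group.

By Theorem 4.1, it suffices to show that the automorphisms of $G$ that preserve $R$ induce a finite subgroup of $\mathrm{Out}(R/\mathrm{Rad}\,R)$.

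Suppose $W$ is of the second kind. It is elliptic in every tree, and its subgroup $R$ fixes at most one vertex. By induction on $m\le n$, the group $W$ lies in the member of $\mathcal R_m$ that contains $R$. So $W=R$, and the assertion holds by hypothesis.

Suppose $W$ is of the first kind. The group $R$ is undistorted in $G$, hence in $W$. So it is relatively quasiconvex, and is itself hyperbolic relative to a finite family $\mathcal F$ of small subgroups [Hr, Theorems 1.5 and 9.1]. We may discard the virtually cyclic members of $\mathcal F$. The conjugates of the remaining ones are the maximal small subgroups of $R$ that are not virtually cyclic, so $\mathrm{Aut}(R)$ permutes them.

Let $V\in\mathcal R_{n-1}$ contain $R$. Let $\mathcal E_R$ be the set of edge stabilizers of reduced JSJ trees of $V$ that lie in $R$. It is invariant under the automorphisms of $G$ that preserve $R$. By Lemma 1.4, it consists of finitely many $R$-conjugacy classes. It contains the incident edge groups, so $R$ is rigid relative to it.

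Each member of $\mathcal E_R$ is parabolic or virtually cyclic. So a finite index subgroup of our automorphisms preserves each conjugacy class in $\mathcal F$, and acts by conjugation on each virtually cyclic member of $\mathcal E_R$. Suppose its image in $\mathrm{Out}(R)$ were infinite. By [GL2, Corollary 7.13], $R$ would split over a virtually cyclic or parabolic subgroup, relative to $\mathcal F$ and to those members. All of $\mathcal E_R$ would be elliptic in this splitting, contradicting rigidity.

Hence $M_n(G)$ has finite index in $\mathrm{Out}(G)$. Finally, $\mathrm{Aut}(G)$ is an extension of $\mathrm{Out}(G)$ by $G/Z(G)$. ∎

The curvature assumption cannot be removed from either theorem. The group $BS(2,4)$ has a hierarchy of height one that ends in $\mathbb Z$, and its outer automorphism group is not finitely generated [CL].
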